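\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Wc}{\mathcal W}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Growth of Sobolev norms and trapping]{Growth of Sobolev norms for small solutions of the cubic Schr\"odinger equation on asymptotically Euclidean manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
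\begin{abstract}
We show that trapped geodesics can destroy small data scattering for the nonlinear Schr\"odinger equation. For every $d\geq6$ we construct a smooth metric on $\R^d$, Euclidean outside a ball, with the following property. For every large $s$, the defocusing cubic equation has global solutions with arbitrarily small data in $H^s$ whose $H^s$ norm in that ball grows at least like a positive power of time. This is impossible under the polynomial resolvent bound used to prove global in time Strichartz estimates. The proof builds an infinite cascade inside a region of stable trapping and steers it by weak waves arriving from infinity.
\end{abstract}
\maketitle

\section{Introduction}
Let $g$ be a smooth metric on $\R^d$ and $P=-\Delta_g$. We study the defocusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu-Pu=|u|^2u,\qquad u_{|t=0}=u_0 .
\end{equation}
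When $g=\mathrm{Id}$, $d\geq3$ and $s>d/2$, small data in $H^s$ give global solutions which stay small and scatter, i.e. $e^{itP}u(t)$ converges in $H^s$. This is a basic application of global in time Strichartz estimates.

Much work has gone into extending these estimates to asymptotically Euclidean metrics, that is, uniformly elliptic metrics such that for some $\rho>0$
\begin{equation}\label{longrange}
|\partial^\beta(g^{jk}(x)-\delta_{jk})|\leq C_\beta\scal{x}^{-\rho-|\beta|}.
\end{equation}
For small or non-trapping perturbations we refer to Bouclet--Tzvetkov \cite{BT}, Tataru \cite{Ta} and Hassell--Zhang \cite{HZ}. Burq--Guillarmou--Hassell \cite{BGH} allowed hyperbolic trapping under a pressure condition, which has since been removed for certain negatively curved surfaces \cite{HSTZ,Zh}. Bouclet--Mizutani \cite{BM} and, for fractional operators, Dinh \cite{Di} proved that for $d\geq3$ the low frequency estimates hold for every such metric. They also proved the high frequency estimates outside a compact set when the trapping is \emph{temperate}, meaning that for some $M$ and all $\chi\in C_0^\infty(\R^d)$
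\begin{equation}\label{temperate}
\|\chi(P-\lambda\pm i0)^{-1}\chi\|_{L^2\to L^2}\lesssim_\chi\lambda^M,\qquad\lambda\geq1.
\end{equation}
These results easily give the following statement.

\begin{prop}\label{prop:temperate}
Let $d\geq3$ and let $g$ satisfy \eqref{longrange} and \eqref{temperate}. For every large $s$ there is $\delta>0$ such that, if $\|u_0\|_{H^s}\leq\delta$, the solution of \eqref{nls} is global, bounded in $H^s$, and scatters in $H^s$.
\end{prop}

Condition \eqref{temperate} fails in the presence of stable trapping. Linear waves still leave every compact set, but they may do so only logarithmically fast, see Burq \cite{Bu}. It is then unclear whether the Euclidean ends or the trapping govern small nonlinear waves. In general relativity, Keir \cite{Ke} suggested that stable trapping causes nonlinear instability. Benomio, C\'ardenas-Avenda\~no, Pretorius and Sullivan \cite{BCPS} observed numerically a cascade to high frequencies for the cubic wave equation on an asymptotically flat space-time with stable trapping. Kehle--Moschidis \cite{KM} proved norm inflation for a quasilinear wave equation on Schwarzschild--AdS, where infinity is reflecting.

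For \eqref{nls}, the growth of Sobolev norms is a question of Bourgain \cite{Bo}. On $\mathbb T^2$, large finite growth was obtained by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} and Guardia--Kaloshin \cite{GK}, and unbounded orbits very recently by Chen \cite{Ch}. Hani--Pausader--Tzvetkov--Visciglia \cite{HPTV} had found unbounded orbits on $\R\times\mathbb T^2$. These constructions use that dispersion is absent or very weak. Already on $\R^n\times\mathbb T^2$ with $n\geq2$, small solutions scatter \cite{TV}.

Our main result shows that an infinite cascade can occur even when the metric is exactly Euclidean outside a compact set.

\begin{theorem}\label{thm:main}
Let $d\geq6$ and $c=10^{-4}$. There exist a smooth metric $g$ on $\R^d$, equal to the Euclidean metric outside a ball $K$, and a number $s_*$ with the following property. For all $s\geq s_*$ and $\delta>0$, equation \eqref{nls} has a solution $u\in C([0,\infty),H^{(1+c)s})$ such that
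\[
\|u(0)\|_{H^{(1+c)s}}\leq\delta,\qquad \sup_{t\geq0}\|u(t)\|_{H^{s/2}}\leq\delta,
\]
and
\begin{equation}\label{growth}
\|u(t)\|_{H^s(K)}\geq t^{c}\qquad\text{for all large }t.
\end{equation}
In particular, small data scattering fails in $H^s$ for every $s\geq s_*$.
\end{theorem}

To our knowledge, it was not known before that small data scattering for \eqref{nls} can fail on an asymptotically Euclidean manifold.

\begin{rem}
\begin{itemize}
\item[1.] The growth takes place in a fixed ball and holds for all large times. The solution remains small far above the scaling regularity, so the supercritical character of \eqref{nls} plays no role. Neither does the sign of the nonlinearity.
\item[2.] We use an action of $\mathbb T^3$ by rotations, which is the reason for the restriction $d\geq6$. The exponent $c$ is not optimized. We do not treat Schwartz data, generic metrics with stable trapping, or scattering in the energy space.
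\end{itemize}
\end{rem}

Let us describe the proof. The metric traps modes indexed by their angular momenta $(\mu,k)\in\Z\times\Z^2$. We call $\mu$ the \emph{charge}. The frequency of such a mode is $E_\mu+|k|^2$, as on a flat torus, and its lifetime is about $e^{2S\mu}$ for some $S>0$, \emph{independently of $k$}. With $\mu$ of order $\log|k|$, we can therefore choose the lifetime slightly longer or slightly shorter than the nonlinear time. In addition, the amplitudes of the modes with bounded $k$ can be prescribed at will by sending waves from infinity. These waves have logarithmically small frequency, so they cost very little in $H^s$. All of them are part of the initial datum.

At stage $j$, four modes with $|k|=2^{j/2}$ are moved to a higher charge. They then collide with a prescribed mode and create four modes with $|k|=2^{(j+1)/2}$. What is left of the old modes is moved to a lower charge and leaks out. The amplitude decreases by a fixed factor at each stage, but more slowly than $|k|^{-s}$. An exact solution is obtained by integrating backward from $t=+\infty$.

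Several ingredients come from earlier work. Transfer along rectangles is the mechanism of \cite{CKSTT}, and the sequence of rotated squares appears in Carles--Faou \cite{CF}. Steering the equation through a few modes is an idea from control theory, see Sarychev \cite{Sa}. The backward construction goes back to Merle \cite{Me}. Our resolvent estimate adapts the energy method of Cardoso--Vodev \cite{CV} and Datchev \cite{Da}, and the trapped modes are shape resonances in the sense of \cite{HS}.

Here is the plan. Section 2 defines the metric and proves resolvent estimates. Section 3 reduces Theorem \ref{thm:main} to the construction of an approximate solution. The linear waves which enter and leave the trap are built in Section 4, and the cascade in Section 5. Proposition \ref{prop:temperate} is proved in Section 6.

\smallskip\noindent\textbf{Notation.} Throughout, $\ep=10^{-3}$. Given $s$, we put $s_0=s/(1+\ep/3)$ and let $\sigma$ be the smallest even integer with $\sigma\geq(1+\ep/3)s$. We set
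\[
\|v\|_{q,N}=\sum_{n\leq\sigma}N^{-n}\|\nabla^nv\|_{L^q(\R^d)}.
\]
Constants in $\lesssim$ may depend on $d$, $g$ and $s$. We say so explicitly when a constant is independent of $s$.

\section{The metric and resolvent estimates}
\subsection{The metric}
Write the points of $\R^d=\C^3\times\R^{d-6}$ as $(x_1e^{i\theta_1},x_2e^{i\theta_2},x_3e^{i\theta_3},x'')$ with $x_i\geq0$, and let $r$ be the Euclidean norm. A function is \emph{invariant} if it does not depend on $\theta$. Let $r_0$ be large, and choose smooth functions as follows.
\begin{itemize}
\item $\Upsilon$ is non-decreasing, $\Upsilon(t)\geq t$, $\Upsilon=1$ on $[0,1/2]$, and $\Upsilon(t)=t$ for $t\geq2$.
\item $\zeta(r)$ is non-increasing, equals $1$ exactly on $[0,r_0+3]$, and vanishes for $r\geq r_0+4$.
\item $\Xi$ is invariant, $\partial_r\Xi\leq0$, and $\Xi=\sum_i(x_i^2/r^2-1/3)^2+|x''|^2/r^2$ for $r\geq1$.
\item $a(r)=\mathsf a(r-r_0)$. Here $\mathsf a$ is constant on $(-\infty,-1]$ and zero on $[5,\infty)$, with $\mathsf a'<0$ on $(-1,0)\cup(1,5)$, $\mathsf a'>0$ on $(0,1)$, $\mathsf a''(0)>0$ and $\mathsf a(2)=\mathsf a(0)$.
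\end{itemize}
Define non-negative functions in $C_0^\infty(\R^d)$ by
\[
B_1=\zeta\big(\Upsilon(x_1^{-2})-x_1^{-2}+\Xi\big)+a,\qquad B_i=\zeta\big(\Upsilon(x_i^{-2})-x_i^{-2}\big),\quad i=2,3,
\]
and define $g$ by
\[
g^{-1}=\mathrm{Id}+\sum_{i=1}^3B_i\,\partial_{\theta_i}\otimes\partial_{\theta_i}.
\]
This metric is Euclidean outside $K=\{r\leq r_0+6\}$. Let $|g|=\sqrt{\det g}$. Replacing $u$ by $|g|^{1/2}u$, which changes Sobolev norms to equivalent ones, turns \eqref{nls} into
\begin{equation}\label{nls2}
i\partial_tu-Hu=\Nc(u):=|g|^{-1}|u|^2u,\qquad H=-\Delta-\sum_iB_i\partial_{\theta_i}^2+V.
\end{equation}
Here $V\in C_0^\infty$ is real and invariant, and $H\geq0$ is self-adjoint for the Lebesgue measure.

The \emph{sector} $(\mu,k)\in\Z\times\Z^2$ consists of the products of $e^{i(\mu\theta_1+k_1\theta_2+k_2\theta_3)}$ with an invariant function. With $A_i=x_i^{-2}+B_i$, the operator $H$ acts on the invariant factor as
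\[
-\Delta+\mu^2A_1+k_1^2A_2+k_2^2A_3+V .
\]
From the definitions,
\begin{gather}
\partial_rA_2\leq0,\qquad\partial_rA_3\leq0,\qquad\partial_r(A_1-a)\leq-2(1-\zeta)r^{-3},\label{monotone}\\
A_2,A_3\geq1\ \text{ for }r\leq r_0+3,\ \text{ with equality if moreover }x_2,x_3\geq2 .\label{plateau}
\end{gather}
In $\{r<r_0+2\}$ we have $A_1=\Upsilon(x_1^{-2})+\Xi+a$. This function attains its minimum $A_0=1+a(r_0)$ only on the torus $\{x_i=r_0/\sqrt3,\ x''=0\}$, and the minimum is transversally non-degenerate. Let $\ell$ be the Agmon distance to this torus, i.e. the distance in $\{r<r_0+2\}$ for the Euclidean metric multiplied by $A_1-A_0$. Then
\[
\ell\geq\ell_0(r):=\int_{[0,r]\cap[r_0,r_0+2]}\sqrt{a-a(r_0)}\,dr' .
\]
The number $S=\ell_0(r_0+2)$ does not depend on $r_0$, whereas $\ell$ is at least a constant times $r_0$ on $\{\min_ix_i\leq2\}$. We fix $r_0$ so large that $x_1,x_2,x_3>2$ wherever $\ell\leq S$.

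\subsection{Trapped modes}
We work with a large parameter $N$ and a small parameter $z$ satisfying
\begin{equation}\label{zN}
N^{-2s}\leq z\leq N^{-s_0}.
\end{equation}
A \emph{charge} is an integer $\mu$ with $\big|S\mu/|\log z|-1\big|\leq7\ep$. A \emph{label} is a pair $\alpha=(\mu,k)$ where $\mu$ is a charge and $|k|\leq10N$.

Let $\eta>0$ be small. We write $X\la Y$, or $Y\ga X$, if $X\lesssim N^Cz^{-C\eta}Y$ with $C$ independent of $s$ and $\eta$. Only finitely many such exponents $C$ occur below. We fix $\eta$ so small, and take $s_*$ so large, that all the factors $N^Cz^{-C\eta}$ are at most $z^{-\ep/100}$. Note that every power of $\mu$ is $\la1$, and so is $e^{\eta\mu}$.

Define $r_1<r_2$ by $\ell_0(r_1)=(1-2\eta)S$ and $\ell_0(r_2)=(1-\eta)S$. Let $\chi$ be an invariant cutoff, supported in $\{\ell<(1-2\eta)S\}$ and equal to $1$ near $\{\ell\leq(1-3\eta)S\}$. Let
\[
L_\mu=-\Delta+\mu^2A_1+V
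\]
act on invariant functions on $\{r<r_2\}$, with the Dirichlet condition. Denote by $E_\mu$ its lowest eigenvalue and by $\varphi^D_\mu>0$ the eigenfunction with maximum $1$. In the variables $(x_1,x_2,x_3,x'')$ this is a single non-degenerate well, with semi-classical parameter $1/\mu$. The harmonic approximation and the Agmon estimates \cite[Chapters 4 and 6]{DS}, together with interior elliptic regularity, give the following standard facts.

\begin{lem}\label{lem:well}
\begin{itemize}
\item[1.] $E_\mu=A_0\mu^2+A_0'\mu+O(1)$ for some constant $A_0'$, and the gap above $E_\mu$ is $\gtrsim\mu$.
\item[2.] Rescaled by $\mu^{1/2}$ about the bottom of the well, $\varphi^D_\mu$ converges to a Gaussian, with uniform exponential decay. On $\operatorname{supp}\chi$ one has $|\partial^\beta\varphi^D_\mu|\lesssim\mu^{|\beta|}$ and $|\partial^\beta\varphi^D_\mu|\la e^{-\mu\ell}$.
\item[3.] Let $-C\mu^2\leq E-E_\mu\leq C$. Suppose that $(L_\mu-E)w=f$ and $\|w\|_{L^2}\la1$, where $f$ is supported in $\operatorname{supp}\chi$ and $|\partial^\beta f|\la e^{-\mu\ell}$ for all $\beta$. Then $|\partial^\beta w|\la e^{-\mu\ell}$ on $\operatorname{supp}\chi$.
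\end{itemize}
\end{lem}

For a label $\alpha=(\mu,k)$ we put
\begin{gather*}
\varphi_\mu=\chi\varphi^D_\mu,\qquad\varphi_\alpha=\varphi_\mu e^{i(\mu\theta_1+k_1\theta_2+k_2\theta_3)},\\
\omega_\alpha=E_\mu+|k|^2,\qquad e_\alpha(t)=e^{-i\omega_\alpha t}\varphi_\alpha .
\end{gather*}
By \eqref{plateau}, $H$ acts as $L_\mu+|k|^2$ on $\operatorname{supp}\chi$. Hence $\varrho_\alpha=(H-\omega_\alpha)\varphi_\alpha$ is supported in $\operatorname{supp}\nabla\chi$, and
\begin{equation}\label{quasimode}
\|\varrho_\alpha\|_{2,N}\la e^{-S\mu},\qquad|\scal{\varrho_\alpha,\varphi_\alpha}|\la e^{-2S\mu},\qquad\|\varphi_\alpha\|_{L^2}\ga1 .
\end{equation}

\subsection{Resolvent estimates}
Choose a smooth function $p\geq0$ on $[0,\infty)$, positive at $0$ and supported in $[0,r_0+3]$, such that
\begin{equation}\label{weight}
(p^2-a)'>0\ \text{ on }[0,r_0+4],\qquad|\psi-\ell_0|\leq\eta S,\quad\text{where }\psi(r)=\int_0^rp .
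\end{equation}
It is obtained by taking for $p^2$ the positive part of $(a-a(r_0))\mathbf 1_{\{r\geq r_0\}}+\eta'(1+r)$, with $\eta'$ small, and smoothing the corners. Since $p\geq0$ is smooth, $p'^2\lesssim p$.

Let $R_0^\pm(E)=(-\Delta-E\mp i0)^{-1}$. A function is \emph{outgoing} (resp. \emph{incoming}) if it coincides near infinity with $R_0^+(E)f$ (resp. $R_0^-(E)f$) for some compactly supported $f$. Let $K'=\{r\leq r_0+7\}$.

\begin{lem}\label{lem:carleman}
Let $(\mu,k)$ be a label and $1\leq E\lesssim N^2$. Let $u$ be an outgoing or incoming solution of $(H-E)u=f$ in the sector $(\mu,k)$, with $f$ supported in $K$. Then
\[
\|e^{\mu\psi}u\|_{L^2(K')}\la e^{S\mu}|\im\scal{f,u}|^{1/2}+\|e^{\mu\psi}f\|_{L^2}.
\]
\end{lem}
\begin{proof}
Put $y=r^{(d-1)/2}e^{\mu\psi}u$ and $\tilde f=r^{(d-1)/2}e^{\mu\psi}f$, viewed as functions of $r$ with values in $L^2(\mathbb S^{d-1})$. Then
\[
y''=2\mu p\,y'+\mu p'y+\big(U+\mu^2(a-p^2)-E\big)y-\tilde f,
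\]
where
\[
U=r^{-2}\Big(-\Delta_{\mathbb S}+\tfrac{(d-1)(d-3)}4\Big)+\mu^2(B_1-a)+k_1^2B_2+k_2^2B_3+V.
\]
On the sector we have $-r^{-2}\Delta_{\mathbb S}\geq\mu^2x_1^{-2}+k_1^2x_2^{-2}+k_2^2x_3^{-2}$. So \eqref{monotone} gives
\[
-U'\geq2\mu^2(1-\zeta)r^{-3}-\partial_rV,
\]
uniformly in $k$. Consider
\[
\mathcal E(r)=\|y'\|^2-\scal{(U+\mu^2(a-p^2)-E)y,y}.
\]
Its derivative is
\[
\mathcal E'=4\mu p\|y'\|^2+2\mu p'\re\scal{y,y'}+\scal{(\mu^2(p^2-a)'-U')y,y}-2\re\scal{\tilde f,y'}.
\]
As $p'^2\lesssim p$, the sum of the first two terms is at least $-C\mu\mathbf 1_{\{r\leq r_0+3\}}\|y\|^2$. By \eqref{weight}, for large $\mu$,
\[
\mathcal E'\geq C^{-1}\mu^2\mathbf 1_{\{r\leq r_0+7\}}\|y\|^2-2\|\tilde f\|\,\|y'\| .
\]
We have $\mathcal E(0^+)=0$. The radiation condition and Green's formula give
\[
\mathcal E(\infty)=2\sqrt E\,e^{2\mu\psi(\infty)}|\im\scal{f,u}|.
\]
Finally, the Caccioppoli and Hardy inequalities bound the norm of $y'$ in $L^2(\{r\leq r_0+6\})$ by a constant times $N\|e^{\mu\psi}u\|_{L^2(K')}+\|e^{\mu\psi}f\|_{L^2}$. We conclude by integrating $\mathcal E'$.
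\end{proof}

We now describe the resonance attached to a label. Put $\tau_0=z^{1/10}$.

\begin{prop}\label{prop:resonance}
Let $\alpha=(\mu,k)$ be a label. For $|\tau|\leq\tau_0$ there exist an outgoing function $Y_+(\tau)$ and an incoming function $Y_-(\tau)$ in the sector $\alpha$, and numbers $\Sigma_+(\tau)=\overline{\Sigma_-(\tau)}$, such that
\begin{equation}\label{feshbach}
(H-\omega_\alpha-\tau)(\varphi_\alpha-Y_\pm)=(\Sigma_\pm-\tau)\varphi_\alpha .
\end{equation}
For all $n\leq60/\ep$, all $\beta$, and every fixed ball $B$,
\begin{gather}
N^{-|\beta|}\|\partial^\beta\partial_\tau^nY_\pm\|_{L^\infty(B)}\la e^{-S\mu},\label{Ybound}\\
|\partial^n_\tau\Sigma_\pm|\la e^{-2S\mu},\qquad|\im\Sigma_\pm|\ga e^{-2S\mu}.\label{Sigmabound}
\end{gather}
If $|k|\leq3$, the factor $N^{-|\beta|}$ can be omitted.
\end{prop}
\begin{proof}
We drop the index $\alpha$. Let $\Pi$ be the orthogonal projection on $\C\varphi$, and $E=\omega+\tau$.

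\emph{Step 1.} We claim that every outgoing or incoming solution of $(H+\Pi-E)u=f$ in the sector, with $f$ supported in $K$, satisfies
\begin{equation}\label{apriori}
\|u\|_{L^2(K')}\la\|f\|_{L^2}.
\end{equation}
Apply Lemma \ref{lem:carleman} with the source $f-\Pi u$. Since $\psi\leq\ell+\eta S$, we have $\|e^{\mu\psi}\Pi u\|_{L^2}\la\|u\|_{L^2(K')}$. Also $e^{\mu\psi}\ga e^{S\mu}$ for $r\geq r_1$, and $\scal{\Pi u,u}$ is real. Hence
\[
\|u\|_{L^2(K'\cap\{r\geq r_1\})}\la|\scal{f,u}|^{1/2}+\|f\|_{L^2}+e^{-S\mu}\|u\|_{L^2(K')}.
\]
On functions of the sector supported in $\{r<r_2\}$, \eqref{plateau} and Lemma \ref{lem:well} give
\[
H+\Pi-E\geq L_\mu-E_\mu+\Pi-\tau\geq1/2 .
\]
Let $\chi_*$ be a radial cutoff equal to $1$ for $r\leq r_1$ and supported in $\{r<r_2\}$. It equals $1$ on $\operatorname{supp}\varphi$, so
\[
\tfrac12\|\chi_*u\|_{L^2}^2\leq\re\scal{f,\chi_*^2u}+\|u\nabla\chi_*\|_{L^2}^2 .
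\]
The two estimates together prove \eqref{apriori}.

\emph{Step 2.} The cutoff resolvent of $H+\Pi$ continues meromorphically across the positive axis \cite{SZ}. In the sector it has no pole at $E$, because a pole would produce a non-zero outgoing or incoming solution with $f=0$. Call its boundary values $R^\pm(E)$. Let $\chi_1\in C_0^\infty(K)$ be radial and equal to $1$ near $\{r\leq r_0+5\}$. Then
\begin{equation}\label{exterior}
(1-\chi_1)R^\pm=R_0^\pm\big(1-\chi_1+[\Delta,\chi_1]R^\pm\big).
\end{equation}
This formula, its transpose and the resolvent identity give Vodev's identity \cite{Vo}:
\[
\partial_ER^\pm=R^\pm\chi_1(2-\chi_1)R^\pm+\big(1-\chi_1-R^\pm[\Delta,\chi_1]\big)(\partial_ER_0^\pm)\big(1-\chi_1+[\Delta,\chi_1]R^\pm\big).
\]
Between cutoffs, the derivatives of $R_0^\pm$ are bounded for $E\geq1$. By induction, \eqref{apriori}, \eqref{exterior} and elliptic regularity show that the first $60/\ep$ derivatives of $R^\pm$ have norm $\la1$ from $L^2(K)$ to $H^1(B)$.

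\emph{Step 3.} Put $Y_\pm=R^\pm(E)\varrho$ and define $\Sigma_\pm$ by $\Pi Y_\pm=\Sigma_\pm\varphi$. Then \eqref{feshbach} holds. Estimate \eqref{Ybound} follows from \eqref{quasimode}, Step 2 and elliptic regularity, in which each derivative costs $\mu+|k|$. Pairing the equation for $Y_\pm$ with $\varphi$ gives
\[
(1-\tau)\Sigma_\pm\|\varphi\|_{L^2}^2=\scal{\varrho,\varphi}-\scal{R^\pm\varrho,\varrho}.
\]
This proves $\Sigma_+=\overline{\Sigma_-}$ and the upper bounds in \eqref{Sigmabound}.

For the lower bound, apply Lemma \ref{lem:carleman} to $u=\varphi-Y_+$ and $f=(\Sigma_+-\tau)\varphi$. Here
\[
\im\scal{f,u}=\|\varphi\|^2_{L^2}\im\big[(\Sigma_+-\tau)(1-\overline{\Sigma_+})\big]=\|\varphi\|_{L^2}^2(1-\tau)\im\Sigma_+ .
\]
We obtain $1\la e^{S\mu}|\im\Sigma_+|^{1/2}+|\Sigma_+-\tau|$. The last term is $\lesssim z^{1/10}$ and can be absorbed.
\end{proof}

\section{Reduction of the problem}
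Let $j_0$ be large, depending on $s$ and $\delta$. For $j\geq j_0$ we set
\[
N_j=2^{j/2},\qquad z_j=N_{j_0}^{-s}N_j^{-s_0},\qquad\kappa=z_{j+1}/z_j=2^{-s_0/2}.
\]
Each pair $(N_j,z_j)$ satisfies \eqref{zN}. Implicit constants do not depend on $j$ or $j_0$.

\begin{prop}\label{prop:approx}
There is a constant $A$, independent of $s$, such that the following holds for $s\geq s_*$ and $j_0$ large. There exist times $0=t_{j_0}<t_{j_0+1}<\cdots$ with $t_{j+1}-t_j\sim z_j^{-2}$, and a function $u_a:[0,\infty)\to H^\sigma$ which is continuous except for finitely many jumps in each $I_j=[t_j,t_{j+1}]$, with these properties.
\begin{itemize}
\item[1.] $\int_{I_j}\|u_a\|^2_{L^\infty}dt\leq A$ and $\int_{I_j}\|u_a\|^2_{\infty,N_j}dt\lesssim1$.
\item[2.] Let $\mathcal R=(i\partial_t-H)u_a-\Nc(u_a)$, the jumps being counted as point masses in time. Then $\int_{I_j}\|\mathcal R\|_{2,N_j}\lesssim z_j^{1+3\ep/2}$.
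\item[3.] $\|u_a(0)\|_{H^\sigma}+\sup_t\|u_a(t)\|_{H^{s/2}}\to0$ as $j_0\to\infty$.
\item[4.] For each $t\in I_j$ there is a label $\alpha=(\mu,k)$ with $|k|\geq N_j/2$ such that $|\scal{u_a(t),\varphi_\alpha}|\gtrsim z_j^{1+\ep/100}$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The main point is that the amplification of errors during one stage does not depend on $s$. Let $h_j=(LN_j)^{-1}$, where $L$ is a large constant depending on $s$, and put
\[
\|w\|_{(j)}=\|(1+h_j^2H)^{\sigma/2}w\|_{L^2}.
\]
This norm is equivalent to $\sum_{n\leq\sigma}h_j^n\|\nabla^nw\|_{L^2}$, with constants independent of $h_j$. It is preserved by $e^{-itH}$ and by complex conjugation, and $\|w\|_{(j)}\leq2^{\sigma/2}\|w\|_{(j+1)}$. We expand the differential operator $(1+h_j^2H)^{\sigma/2}$ by the Leibniz rule, and note that each derivative falling on $u_a$ or $|g|^{-1}$ gains a factor $L^{-1}$. With the Sobolev embedding for the nonlinear terms in $w$, this gives
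\begin{align*}
\|\Nc(u_a+w)-\Nc(u_a)\|_{(j)}\leq{}&\big(C_0\|u_a\|_{L^\infty}^2+C_sL^{-1}\|u_a\|^2_{\infty,N_j}\big)\|w\|_{(j)}\\
&+C_s\big(h_j^{-d/2}\|u_a\|_{\infty,N_j}\|w\|^2_{(j)}+h_j^{-d}\|w\|^3_{(j)}\big),
\end{align*}
where $C_0=3\sup|g|^{-1}$. Fix $L$ so that $C_sL^{-1}\int_{I_j}\|u_a\|_{\infty,N_j}^2dt\leq1$.

Given $J$, let $u_a+w$ be the solution of \eqref{nls2} with $w(t_J)=0$. We prove by downward induction on $j<J$ that it exists on $I_j$ and that
\begin{equation}\label{bootstrap}
\sup_{t\in I_j}\|w(t)\|_{(j)}\leq z_j^{1+\ep}.
\end{equation}
As long as this bound holds, the second line above is $b(t)\|w\|_{(j)}$ with
\[
\int b\,dt\lesssim h_j^{-d/2}z_j^{\ep}+h_j^{-d}z_j^{2\ep}=o(1).
\]
Gronwall's inequality, Item 2 and the induction hypothesis then yield
\[
\|w(t)\|_{(j)}\leq e^{C_0A+2}\big(2^{\sigma/2}\kappa^{1+\ep}+Cz_j^{\ep/2}\big)z_j^{1+\ep}.
\]
Now $2^{\sigma/2}\kappa^{1+\ep}\leq2^{1-\ep s/8}$. For $s_*$ and $j_0$ large, the right hand side is therefore at most $z_j^{1+\ep}/2$. A continuity argument and the local theory in $H^\sigma$ give \eqref{bootstrap}.

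Let $J\to\infty$. The solutions are bounded in $H^\sigma$ on each bounded time interval, so a subsequence converges weakly, and also locally uniformly in $(t,x)$. The limit $u$ solves \eqref{nls2} and satisfies \eqref{bootstrap}. By uniqueness it belongs to $C([0,\infty),H^\sigma)$.

The smallness assertions follow from Item 3 and \eqref{bootstrap}, since $N_{j_0}^\sigma z_{j_0}\to0$ and $N_j^{s/2}z_j\leq z_j^{0.4}$. For $t\in I_j$, Item 4 and \eqref{bootstrap} give $|\scal{u(t),\varphi_\alpha}|\gtrsim z_j^{1+\ep/100}$. Expanding in Fourier series in $\theta$, we get
\[
\|u(t)\|_{H^s(K)}\gtrsim N_j^sz_j^{1+\ep/100}\geq C(j_0)^{-1}z_j^{-\ep/4}.
\]
Since $t\lesssim z_j^{-2}$ and $\ep/8>10^{-4}$, this proves \eqref{growth}.
\end{proof}

\section{Linear waves outside compact sets}
In this section $\alpha=(\mu,k)$ is a label, and we omit it from the notation. If $|k|\leq3$, all the estimates hold with $N$ replaced by $1$ in the norms $\|\cdot\|_{q,N}$.

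\begin{lem}\label{lem:packet}
Let $b$ be smooth and supported in $|\tau|\leq\tau_0$, and let
\[
\Yc(t)=\int e^{-i(\omega+\tau)t}b(\tau)Y_\pm(\tau)d\tau .
\]
Then
\begin{gather*}
\sup_t\|\Yc\|_{\infty,N}\la e^{-S\mu}\|b\|_{L^1},\\
\sup_t\|\Yc\|_{2,N}+\Big(\int\|\Yc\|^2_{\infty,N}dt\Big)^{1/2}\la e^{-S\mu}\|b\|_{L^2}.
\end{gather*}
Suppose in addition that $|\partial_\tau^n(e^{-i\tau t_0}b)|\la z^{-4}\Theta^n$ for $n\leq60/\ep$, where $\Theta\geq z^{-1}$. Then
\[
\|\Yc(t)\|_{\infty,N}\la\big(e^{-S\mu}\|b\|_{L^1}+z\big)|t-t_0|^{-2}\qquad\text{for }|t-t_0|\geq2\Theta^{1+\ep/2}.
\]
\end{lem}
\begin{proof}
On a fixed ball, the first two estimates follow from \eqref{Ybound} and the Plancherel theorem. Under the additional assumption, $60/\ep$ integrations by parts show that $\Yc$ and its normalized derivatives are $O(|t-t_0|^{-10})$ on that ball for $|t-t_0|\geq\Theta^{1+\ep/2}$.

By \eqref{exterior},
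\[
(1-\chi_1)\Yc(t)=\pm i\int_{\pm(t-t')>0}e^{i(t-t')\Delta}f(t')dt',\qquad f=[\Delta,\chi_1]\Yc .
\]
The source $f$ is supported in $K$ and obeys the local estimates just proved. For such functions, $\|e^{it\Delta}f\|_{L^\infty}\lesssim\scal{t}^{-3}\|f\|_{H^d}$. Moreover, by Kato's smoothing estimate on $\R^d$, the $L^2$ norm of the integral is $\lesssim\|f\|_{L^2(\R,L^2)}$. These two facts and Young's inequality give the first two estimates. The last one follows by splitting the integral at $|t'-t_0|=\Theta^{1+\ep/2}$.
\end{proof}

The next proposition says that a mode can be stored, prescribed, or released.

\begin{prop}\label{prop:waves}
Let $z^{-3/2}\leq T\leq z^{-2}$.
\begin{itemize}
\item[1.] If $T^{1/2}e^{-S\mu}\lesssim z^{2\ep}$, there is $\vartheta$ such that
\[
\|\vartheta\|_{2,N}+\|\vartheta\|_{\infty,N}+T\|(H-\omega)(\varphi+\vartheta)\|_{2,N}\la z^{2\ep}.
\]
\item[2.] Let $|k|\leq3$ and $T_*=z^{2\ep}T$. Let $F,G$ be smooth functions, supported in an interval of length $T$ centered at $t_0$, with
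\[
|\partial_t^nF|\lesssim T^{-1/2}T_*^{-n},\qquad|\partial_t^nG|\lesssim T^{-3/2}T_*^{-n}\qquad\text{for all }n.
\]
Then there is a function $D$ on $\R\times\R^d$ such that
\begin{gather}
\|(i\partial_t-H)(Fe+D)-Ge\|_{2,1}\lesssim z^4\scal{t-t_0}^{-4},\label{Deq}\\
\sup_t\|D\|_{\infty,1}\lesssim T^{-3/2}z^{-1.02},\label{Dsup}\\
\sup_t\|D\|_{2,1}+\Big(\int\|D\|^2_{\infty,1}dt\Big)^{1/2}\lesssim T^{-1}z^{-1.02},\label{DL2}\\
\|D(t)\|_{\infty,1}\lesssim z^{1/2}|t-t_0|^{-2}\qquad\text{for }|t-t_0|\geq2T^{1+\ep/2}.\label{Ddecay}
\end{gather}
\item[3.] If $e^{2S\mu}\leq z^{-2+4\ep}$, there is a solution $X$ of $(i\partial_t-H)X=0$ in the sector $\alpha$ such that
\begin{gather*}
\|X(0)-\varphi\|_{2,N}\lesssim z^{1/2},\qquad\|X(t)\|_{2,N}\lesssim1,\qquad\|X(t)\|_{\infty,N}\la1,\\
\|X(t)\|_{\infty,N}\lesssim t^{-2}\qquad\text{for }t\geq z^{-2+2\ep}.
\end{gather*}
\end{itemize}
\end{prop}
\begin{proof}
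Let $\chi_0\in C_0^\infty((-1,1))$ be equal to $1$ near $0$.

1. Take $\vartheta=-\chi_0(r/T)Y_+(0)$. By \eqref{feshbach},
\[
(H-\omega)(\varphi+\vartheta)=\Sigma_+(0)\varphi+[\Delta,\chi_0(r/T)]Y_+(0).
\]
We use \eqref{exterior}, \eqref{Ybound} and the classical bound $\|R_0^+(E)f\|_{L^2(r\leq T)}\lesssim T^{1/2}\|f\|_{L^2}$, valid for $f$ supported in $K$ and $E\geq1$. They show that $Y_+(0)$ and its normalized derivatives have $L^2$ norm $\la T^{1/2}e^{-S\mu}$ on $\{r\leq T\}$. The claim follows from \eqref{Sigmabound} and the Sobolev embedding.

2. Write $F(t)=\int e^{-i\tau t}\hat F(\tau)d\tau$, and similarly for $G$. Define $b_\pm(\tau)$ by the linear system
\[
b_++b_-=\chi_0(\tau/\tau_0)\hat F,\qquad(\tau-\Sigma_+)b_++(\tau-\Sigma_-)b_-=\chi_0(\tau/\tau_0)\hat G,
\]
whose determinant is $2i\im\Sigma_+$. Put
\[
D=-\sum_\pm\int e^{-i(\omega+\tau)t}b_\pm Y_\pm\,d\tau .
\]
Let $F_\flat$ and $G_\flat$ be obtained from $F$ and $G$ by the frequency cutoff $\chi_0(\tau/\tau_0)$. By \eqref{feshbach},
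\[
(i\partial_t-H)(F_\flat e+D)=G_\flat e .
\]
Since $\tau_0T_*\geq z^{-1}$, the differences $F-F_\flat$ and $G-G_\flat$, with their derivatives, are $O(z^n\scal{t-t_0}^{-n})$ for every $n$. This gives \eqref{Deq}.

By \eqref{Sigmabound} and the definition of a charge,
\[
e^{-S\mu}|b_\pm|\la e^{S\mu}\big(|\hat G|+|\tau\hat F|\big)+e^{-S\mu}|\hat F|\lesssim T^{-1/2}z^{-1-9\ep}\scal{T_*\tau}^{-2}.
\]
The derivative assumption of Lemma \ref{lem:packet} holds with $\Theta=T$. That lemma gives \eqref{Dsup}--\eqref{Ddecay}.

3. Take $X(t)=e^{-itH}\chi_0((H-\omega)/\tau_0)\varphi$. The first three estimates follow from the spectral theorem, \eqref{quasimode} and the Sobolev embedding.

By Lemma \ref{lem:carleman}, outgoing and incoming solutions for $H$ are unique in the sector. So the boundary values of the resolvent of $H$ exist there, and by \eqref{feshbach} they map $\varphi$ to $(\varphi-Y_\pm)/(\Sigma_\pm-\tau)$. Stone's formula gives
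\[
X(t)=\sum_\pm\int e^{-i(\omega+\tau)t}b_\pm(\tau)(\varphi-Y_\pm)\,d\tau,\qquad b_\pm=\pm\frac{\chi_0(\tau/\tau_0)}{2\pi i(\Sigma_\pm-\tau)}.
\]
By \eqref{Sigmabound}, $|\Sigma_\pm-\tau|\ga|\tau|+e^{-2S\mu}$. Hence $\|b_\pm\|_{L^1}\la1$, and the derivative assumption of Lemma \ref{lem:packet} holds with $\Theta=z^{-2+4\ep}$ and $t_0=0$. Note that $2\Theta^{1+\ep/2}\leq z^{-2+2\ep}$. The lemma bounds the terms containing $Y_\pm$. The terms containing $\varphi$ are $O(t^{-10})$ by integration by parts.
\end{proof}

\section{The cascade inside compact sets}
\subsection{Cubic interactions}
Consider a triple of labels $\alpha_i=(\mu_i,k_i)$, $i=1,2,3$. Its \emph{output} is $\alpha=(\mu,k)=\alpha_1-\alpha_2+\alpha_3$, and in all the cases below this is again a label. We have
\[
|g|^{-1}e_{\alpha_1}\overline{e_{\alpha_2}}e_{\alpha_3}=\Psi\,e^{i(\mu\theta_1+k\cdot(\theta_2,\theta_3))}e^{-i(\omega_\alpha+\Omega)t},\qquad\Psi=|g|^{-1}\varphi_{\mu_1}\varphi_{\mu_2}\varphi_{\mu_3},
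\]
with the detuning
\begin{equation}\label{detuning}
\Omega=E_{\mu_1}-E_{\mu_2}+E_{\mu_3}-E_\mu-2(k_1-k_2)\cdot(k_3-k_2).
\end{equation}
We call the triple \emph{resonant} if $\mu_2\in\{\mu_1,\mu_3\}$ and $(k_1-k_2)\cdot(k_3-k_2)=0$. In that case $\Omega=0$ and $\Psi=|g|^{-1}\varphi_\mu\varphi_{\mu_2}^2$, and we set
\[
c_{\mu\mu_2}=\scal{\Psi,\varphi^D_\mu}/\scal{\varphi_\mu,\varphi_\mu^D}.
\]
By Item 2 of Lemma \ref{lem:well}, these coefficients lie in a compact subset of $(0,\infty)$ independent of $s$. We call the triple \emph{non-resonant} if one of the following holds:
\[
\text{(a)}\quad-C\mu^2\leq\Omega\leq C\ \text{ and }\ |\Omega|\geq1,\qquad\qquad\text{(b)}\quad|\Omega|\geq N/2 .
\]

\begin{lem}\label{lem:corrector}
For each resonant or non-resonant triple there is an invariant function $w$, supported in $\operatorname{supp}\chi$, with $\|w\|_{\infty,1}\la1$ and
\[
\|(E_\mu+\Omega-L_\mu)w-\Psi+c\,\varphi_\mu\|_{\infty,1}\lesssim z^{1/2}.
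\]
Here $c=c_{\mu\mu_2}$ in the resonant case, and $c=0$ otherwise.
\end{lem}
\begin{proof}
In the resonant case, $\Psi-c\varphi_\mu$ is orthogonal to $\varphi_\mu^D$. In case (a), $E_\mu+\Omega$ is at distance at least $1$ from the spectrum of $L_\mu$. In both cases we can solve $(E_\mu+\Omega-L_\mu)w^D=\Psi-c\varphi_\mu$ with $\|w^D\|_{L^2}\lesssim1$. We take $w=\chi w^D$ and use Item 3 of Lemma \ref{lem:well}.

In case (b) we take $w=\sum_{n<n_0}\Omega^{-n-1}(L_\mu-E_\mu)^n\Psi$ with $n_0\geq2s$. The error is $\Omega^{-n_0}(L_\mu-E_\mu)^{n_0}\Psi$, which is $\la N^{-n_0}\leq z$.
\end{proof}

Let $I$ be an interval of length $T\in[z^{-3/2},z^{-2}]$. Consider a bounded number of labels with smooth amplitudes $Z_\alpha(t)$, divided into two classes.
\begin{itemize}
\item \emph{Active} labels satisfy $T^{1/2}e^{-S\mu}\lesssim z^{2\ep}$ and $|\partial_t^nZ_\alpha|\lesssim zT^{-n}$.
\item \emph{Controlled} labels satisfy $|k|\leq3$ and $|\partial_t^nZ_\alpha|\lesssim T^{-1/2-n}$, and $Z_\alpha$ is supported in the middle half of $I$.
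\end{itemize}
We may discard any triple with $\int_I|Z_{\alpha_1}Z_{\alpha_2}Z_{\alpha_3}|dt\lesssim z^{1+2\ep}$. Assume that every remaining triple is resonant or non-resonant, and that the outputs of the resonant ones are among our labels. Let
\[
Q_\alpha=\sum c_{\mu\mu_2}Z_{\alpha_1}\overline{Z_{\alpha_2}}Z_{\alpha_3},
\]
the sum being over the remaining resonant triples with output $\alpha$.

\begin{lem}\label{lem:interval}
Suppose that $i\dot Z_\alpha=Q_\alpha$ for every active label. Then there exist a function $v$ on $I$ and, for each controlled label, a wave $D_\alpha$ as in Item 2 of Proposition \ref{prop:waves} with $F=Z_\alpha$, such that
\begin{gather}
\sup_{t\in I}\Big\|v-\sum_\alpha Z_\alpha e_\alpha\Big\|_{q,N}\la z^{1+2\ep},\qquad q=2,\infty,\label{vclose}\\
\int_I\Big\|(i\partial_t-H)\Big(v+\sum_\alpha D_\alpha\Big)-\Nc(v)\Big\|_{2,N}dt\la z^{1+2\ep}.\label{vres}
\end{gather}
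\end{lem}
\begin{proof}
For a controlled label, take for $G$ the product of $Q_\alpha$ with a cutoff which vanishes near the endpoints of $I$ and equals $1$ at distance at least $T_*$ from them. Near the endpoints $|Q_\alpha|\lesssim z^3$, so $\int_I|G-Q_\alpha|\lesssim z^3T_*\leq z^{1+2\ep}$. With $v_0=\sum_\alpha Z_\alpha e_\alpha$, put
\[
v=v_0+\sum_{\alpha\text{ active}}Z_\alpha e^{-i\omega_\alpha t}\vartheta_\alpha+\sum Z_{\alpha_1}\overline{Z_{\alpha_2}}Z_{\alpha_3}\,w\,e^{i(\mu\theta_1+k\cdot(\theta_2,\theta_3))}e^{-i(\omega_\alpha+\Omega)t}.
\]
Here $\vartheta_\alpha$ comes from Proposition \ref{prop:waves}, the last sum is over the remaining triples, and $w$ comes from Lemma \ref{lem:corrector}. That sum is $\la T^{-3/2}\leq z^{9/4}$, so \eqref{vclose} holds.

Apply $i\partial_t-H$ to $v+\sum D_\alpha$. The first two terms of $v$ and the $D_\alpha$ produce $\sum Q_\alpha e_\alpha$. The last term of $v$ produces $\Nc(v_0)-\sum Q_\alpha e_\alpha$. After integration over $I$, the errors are as follows.
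\begin{itemize}
\item The discarded triples and $G-Q_\alpha$ contribute $O(z^{1+2\ep})$, and \eqref{Deq} contributes $O(z^4)$.
\item The terms $Z_\alpha(H-\omega_\alpha)(\varphi_\alpha+\vartheta_\alpha)$ and $\dot Z_\alpha\vartheta_\alpha$ are $\la z^{1+2\ep}$.
\item The time derivative of $Z_{\alpha_1}\overline{Z_{\alpha_2}}Z_{\alpha_3}$ contributes $\la T^{-3/2}$.
\item The error in Lemma \ref{lem:corrector} contributes $O(z^{1/2}T^{-1/2})=O(z^{5/4})$.
\end{itemize}
Finally $\|v\|_{\infty,N}+\|v_0\|_{\infty,N}\lesssim T^{-1/2}$. So \eqref{vclose} gives $\int_I\|\Nc(v)-\Nc(v_0)\|_{2,N}dt\la z^{1+2\ep}$.
\end{proof}

\subsection{Exchanges}
Let $\mu,\mu'$ be charges with $|\mu-\mu'|$ larger than a constant independent of $s$, and such that $2\mu-\mu'$ and $2\mu'-\mu$ are charges too. Let $q\in\Z^2$ with $0<|q|\leq2$. Take $T=z^{-3/2}$ and the two controlled labels
\[
\pi_1=(\mu,0),\qquad\pi_2=(\mu',q),
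\]
with amplitudes $F_1,F_2$. Assume that each active label is of the form $(\mu,k)$ or $(\mu',k+q)$, where $N/2\leq|k|\leq2N$ and
\begin{equation}\label{alternative}
k\cdot q=0\qquad\text{or}\qquad|k\cdot q|\geq N/2 .
\end{equation}
When $k\cdot q=0$, we include both $(\mu,k)$ and $(\mu',k+q)$, one of them possibly with zero initial amplitude.

\begin{lem}\label{lem:exchange}
One can choose $F_1,F_2$, with $\int(|F_1|^2+|F_2|^2)dt$ bounded independently of $s$, so that Lemma \ref{lem:interval} applies and the active amplitudes are transformed as follows.
\begin{itemize}
\item[1.] If $k\cdot q=0$, the amplitudes of $(\mu,k)$ and $(\mu',k+q)$ are exchanged, up to non-zero factors. These factors do not depend on $k$, and their moduli are $(c_{\mu'\mu}/c_{\mu\mu'})^{\pm1/2}$.
\item[2.] Every other amplitude is multiplied by a phase which depends only on its charge.
\end{itemize}
\end{lem}
\begin{proof}
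We discard the triples with at least two active labels, whose contribution is $O(z^2T^{1/2})=O(z^{5/4})$. Let us classify the others, up to the symmetry $\alpha_1\leftrightarrow\alpha_3$. Recall that the charge part of \eqref{detuning} is $O(\mu^2)=o(N)$.

If $\alpha_2\in\{\alpha_1,\alpha_3\}$, the triple is resonant and its output is the third label. If $\alpha_2$ is active, then $\alpha_1$ and $\alpha_3$ are controlled and $|\Omega|\gtrsim N^2$. In the remaining cases $\{\alpha_1,\alpha_2\}=\{\pi_1,\pi_2\}$. Write $\alpha_3=(\mu,k)$ or $(\mu',k+q)$, allowing $k=0$. If $|k\cdot q|\geq N/2$, the triple is of type (b). If $k\cdot q=0$, there are two possibilities.
\begin{itemize}
\item The triples $(\pi_2,\pi_1,(\mu,k))$ and $(\pi_1,\pi_2,(\mu',k+q))$ are resonant, with outputs $(\mu',k+q)$ and $(\mu,k)$.
\item For $(\pi_2,\pi_1,(\mu',k+q))$ and $(\pi_1,\pi_2,(\mu,k))$, Lemma \ref{lem:well} gives
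\[
\Omega=-2A_0(\mu-\mu')^2-2|q|^2+O(1)\leq-1 .
\]
These are of type (a).
\end{itemize}
Put $\Gamma_1=2c_{\mu\mu}|F_1|^2+2c_{\mu\mu'}|F_2|^2$ and $\Gamma_2=2c_{\mu'\mu}|F_1|^2+2c_{\mu'\mu'}|F_2|^2$. For $k\cdot q=0$, the amplitudes $Z$ and $Z'$ of $(\mu,k)$ and $(\mu',k+q)$ must solve
\[
i\dot Z=\Gamma_1Z+2c_{\mu\mu'}F_1\overline{F_2}Z',\qquad i\dot Z'=\Gamma_2Z'+2c_{\mu'\mu}F_2\overline{F_1}Z .
\]
For $k\cdot q\neq0$ the coupling terms are absent.

Take $F_i=fe^{-i\int\Gamma_i}$, where $f$ is $T^{-1/2}$ times a real bump function on the scale $T$. This makes sense because $\Gamma_i$ depends only on $f$. Normalize $f$ by $2\sqrt{c_{\mu\mu'}c_{\mu'\mu}}\int f^2=\pi/2$. The functions $x=e^{i\int\Gamma_1}Z$ and $y=e^{i\int\Gamma_2}Z'$ satisfy
\[
i\dot x=2c_{\mu\mu'}f^2y,\qquad i\dot y=2c_{\mu'\mu}f^2x .
\]
After rescaling $y$, this is a rotation by a right angle.
\end{proof}

\subsection{Collisions}
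Let $\mathbf e,\mathbf e'\in\Z^2$ be orthogonal vectors of the same length $|\mathbf e|\leq\sqrt2$, and let $\nu$ be an integer with $\nu|\mathbf e|=N$. We write $[x,y]=x\mathbf e+y\mathbf e'$. Fix a charge $\mu$ with $e^{-S\mu}\leq z^{1+2\ep}$, and consider the nine labels
\[
(\mu,[x,y]),\qquad x,y\in\{-\nu,1,\nu\}.
\]
The label $[1,1]$ is controlled, with amplitude $F$. The other eight are active. Using the middle value $1$ instead of $0$ is what keeps the resonant system finite.

\begin{lem}\label{lem:collision}
Suppose that initially the two labels $[\pm\nu,1]$ have a common amplitude $Z_1$, the two labels $[1,\pm\nu]$ have a common amplitude $Z_2$, and the four corners $[\pm\nu,\pm\nu]$ have amplitude $0$. Suppose also that $|Z_1|/z$ and $|Z_2|/z$ lie in a compact subset of $(0,\infty)$ independent of $s$.

Then there are $T_0,\kappa_0\in(0,1]$, independent of $s$, with the following property. For $T=T_0z^{-2}$ and $0<\kappa\leq\kappa_0$, one can choose $F$ with $|F|\leq z$ so that Lemma \ref{lem:interval} applies, and at the final time the four corners have a common amplitude of modulus $\kappa z$. Throughout the interval, $|Z_1|$ and $|Z_2|$ change by at most a factor $2$, and the corner amplitudes have modulus at most $z$.
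\end{lem}
\begin{proof}
We discard no triple. If $k_i=[x_i,y_i]$, then
\[
\Omega=-2|\mathbf e|^2\big((x_1-x_2)(x_3-x_2)+(y_1-y_2)(y_3-y_2)\big).
\]
This is a polynomial in $\nu$ with bounded integer coefficients. So for large $N$ the triple is resonant, of type (a), or of type (b).

The only negative value of the product $(x_1-x_2)(x_3-x_2)$ is $-(\nu^2-1)$. Its positive values are $(\nu\pm1)^2$, $2\nu(\nu\pm1)$ and $4\nu^2$, and none of them equals $\nu^2-1$. Hence a triple is resonant if and only if
\[
x_2\in\{x_1,x_3\}\quad\text{and}\quad y_2\in\{y_1,y_3\}.
\]
In particular its output belongs to the grid. The resonant system is invariant under the transposition $\nu\leftrightarrow-\nu$ in either coordinate. Thus it reduces to three unknowns: $Z_1$, $Z_2$ and the common amplitude $Z_3$ of the corners.

The only resonant triples with output $[\nu,\nu]$ which contain no corner are $([\nu,1],[1,1],[1,\nu])$ and its reverse. As long as all amplitudes are $O(z)$, we therefore have
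\[
\dot Z_1,\dot Z_2=O(z^3),\qquad i\dot Z_3=2c_{\mu\mu}Z_1Z_2\overline F+O(z^2|Z_3|).
\]
Take $F=\lambda z\,\phi$, where $\lambda\in[0,1]$ and $0\leq\phi\leq1$ is a fixed bump function rescaled to $I$. If $T_0$ is small, the stated bounds hold on $I$, and the final value of $|Z_3|$ is comparable to $\lambda T_0z$. All constants are independent of $s$. The final value depends continuously on $\lambda$, so it takes every value in $[0,\kappa_0z]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}
\emph{Description of one stage.} Let $N=N_j$, $z=z_j$ and $\nu=2^{\lfloor j/2\rfloor}$. Take $\mathbf e=(1,0)$, $\mathbf e'=(0,1)$ if $j$ is even, and $\mathbf e=(1,1)$, $\mathbf e'=(-1,1)$ if $j$ is odd. Let
\[
\mathcal S_j=\{[\pm\nu,0],[0,\pm\nu]\}.
\]
Its points have length $N_j$, and the four corners $[\pm\nu,\pm\nu]$ form exactly $\mathcal S_{j+1}$. We use the charges
\[
m_j=\lceil(1+2\ep)|\log z_j|/S\rceil,\qquad\gamma_j=\lfloor(1-2\ep)|\log z_j|/S\rfloor .
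\]
Since $m_{j+1}-m_j\geq|\log\kappa|/S-1$, the pairs $(m_j,m_{j+1})$ and $(\gamma_j,m_{j+1})$ satisfy the assumptions on $(\mu,\mu')$ in Lemma \ref{lem:exchange} when $s_*$ and $j_0$ are large. The condition $T^{1/2}e^{-S\mu}\lesssim z^{2\ep}$ holds for $\mu=m_j,m_{j+1}$ and all $T\leq z^{-2}$. It holds for $\mu=\gamma_j$ when $T=z^{-3/2}$. We also take $s_*$ so large that $\kappa\leq\kappa_0$.

At time $t_j$ the active labels are $(m_j,k)$, $k\in\mathcal S_j$, with a common amplitude of modulus $z_j$. For $j=j_0$ this is our choice. The interval $I_j$ is the union of seven consecutive intervals.
\begin{enumerate}
\item An exchange with $(\mu,\mu',q)=(m_j,m_{j+1},\mathbf e')$. It moves $(m_j,[\pm\nu,0])$ to $(m_{j+1},[\pm\nu,1])$.
\item An exchange with $(m_j,m_{j+1},\mathbf e)$. It moves $(m_j,[0,\pm\nu])$ to $(m_{j+1},[1,\pm\nu])$.
\item A collision in the charge $m_{j+1}$. It creates the corners, with a common amplitude of modulus $\kappa z_j=z_{j+1}$.
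\item An exchange with $(\gamma_j,m_{j+1},\mathbf e')$. It moves $(m_{j+1},[\pm\nu,1])$ to $(\gamma_j,[\pm\nu,0])$.
\item A pause, defined below.
\item An exchange with $(\gamma_j,m_{j+1},\mathbf e)$. It moves $(m_{j+1},[1,\pm\nu])$ to $(\gamma_j,[0,\pm\nu])$.
\item A pause.
\end{enumerate}
In each exchange, the labels which are not mentioned have $|k\cdot q|\geq(\nu-1)|\mathbf e|^2$. So \eqref{alternative} holds, and their amplitudes only change by a phase. Labels whose amplitude has become zero are dropped.

A \emph{pause} has length $z^{-2+2\ep}$ and no controlled label. At its initial time $t'$, we release the two labels of charge $\gamma_j$. This means that for $t\geq t'$ we replace $Z_\alpha e_\alpha(t)$ by
\[
Z_\alpha e^{-i\omega_\alpha t'}X_\alpha(t-t'),
\]
with $X_\alpha$ from Item 3 of Proposition \ref{prop:waves}. The other amplitudes are kept constant, and Lemma \ref{lem:interval} applies to them with all triples discarded. During the pause we include the two released waves in $v$. Then $\|v\|_{2,N}+\|v\|_{\infty,N}\la z$, so \eqref{vres} remains true.

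At time $t_{j+1}$ only the labels $(m_{j+1},k)$, $k\in\mathcal S_{j+1}$, remain, with a common amplitude of modulus $z_{j+1}$. The construction can thus be iterated, and $|I_j|\sim z_j^{-2}$.

\emph{The approximate solution.} We define $u_a$ as the sum of the function $v$ of the current interval, of the waves $D_\alpha$ of all past, present and future intervals, and of the waves released in all completed pauses. On $I_j$ we write
\[
u_a=v+\Dc+\Wc,
\]
where $\Dc$ is the sum of the waves $D_\alpha$ of the exchanges of stages $j-1$, $j$ and $j+1$. By \eqref{Dsup} and \eqref{DL2} with $T=z^{-3/2}$,
\begin{equation}\label{Dcbound}
\sup_t\|\Dc\|_{\infty,1}\lesssim z_j^{1.23},\qquad\sup_t\|\Dc\|_{2,1}+\Big(\int\|\Dc\|^2_{\infty,1}dt\Big)^{1/2}\lesssim z_j^{0.48}.
\end{equation}
We claim that
\begin{equation}\label{Wbound}
\|\Wc(t)\|_{2,N_j}\lesssim1,\qquad\|\Wc(t)\|_{\infty,N_j}\lesssim z_j^{8/5},\qquad t\in I_j.
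\end{equation}
The first bound follows by summing \eqref{DL2} and the bounds on the released waves. For the second, let $W$ be a term of $\Wc$ coming from stage $i$, and let $t_W$ be its central time or its release time. There are three cases.
\begin{itemize}
\item If $W$ is a released wave, then $i\leq j$ and $t-t_W\geq z_i^{-2+2\ep}$, so Item 3 of Proposition \ref{prop:waves} applies.
\item If $W$ comes from an exchange, then $|i-j|\geq2$ and $|t-t_W|\gtrsim z_i^{-2}$, so \eqref{Ddecay} applies.
\item If $W$ comes from a collision, it is always $O(z_i^{1.98})$ by \eqref{Dsup}, and \eqref{Ddecay} applies when $|t-t_W|\geq z_i^{-2.1}$.
\end{itemize}
In each case
\[
\|W(t)\|_{\infty,N_j}\lesssim z_i^{1/10}\big(z_i^{-2}+|t-t_W|\big)^{-4/5}.
\]
Since $z_i^{-2}+|t-t_W|\gtrsim z_j^{-2}$, summing over $i$ proves \eqref{Wbound}.

\emph{Proof of Item 1.} The modes satisfy $\|\varphi_\alpha\|_{L^\infty}\leq1$ and $\|\varphi_\alpha\|_{\infty,N}\lesssim1$. By Lemmas \ref{lem:exchange} and \ref{lem:collision}, the integral of $(\sum_\alpha|Z_\alpha|)^2$ over the exchanges and the collision is bounded independently of $s$ when $j_0$ is large. The pauses contribute $\la z_j^{2\ep}$. By \eqref{vclose}, \eqref{Dcbound} and \eqref{Wbound}, all other contributions tend to $0$ as $j_0\to\infty$.

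\emph{Proof of Item 2.} The jumps of $u_a$ are $\la z_j^{1+2\ep}$ in $\|\cdot\|_{2,N_j}$, by \eqref{vclose} and the bound on $X(0)-\varphi$. The released waves solve the linear equation. So do the waves $D_\alpha$ outside their own interval, up to the errors \eqref{Deq}, whose sum has integral $O(z_j^4)$ over $I_j$. In view of \eqref{vres}, it remains to compare $\Nc(u_a)$ with $\Nc(v)$. By the Leibniz rule, with $N=N_j$,
\begin{align*}
\|\Nc(u_a)-\Nc(v)\|_{2,N}\lesssim{}&\|v\|_{\infty,N}\|v\|_{2,N}\big(\|\Dc\|_{\infty,N}+\|\Wc\|_{\infty,N}\big)\\
&+\|\Dc\|^2_{\infty,N}\|\Dc\|_{2,N}+\|\Wc\|^2_{\infty,N}\|\Wc\|_{2,N}.
\end{align*}
We have $\int_{I_j}\|v\|_{\infty,N}\|v\|_{2,N}dt\lesssim1$. By \eqref{Dcbound} and \eqref{Wbound}, the integral of the right hand side over $I_j$ is
\[
\lesssim z_j^{1.23}+z_j^{1.44}+z_j^{16/5-2}\lesssim z_j^{6/5}.
\]

\emph{Proof of Item 3.} At every time, the sum of all the waves $D_\alpha$ has $H^\sigma$ norm $\lesssim\sum_iz_i^{0.48}$. At time $0$ nothing has been released and no controlled amplitude is present, so
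\[
\|v(0)\|_{H^\sigma}\lesssim N_{j_0}^\sigma z_{j_0}=N_{j_0}^{\sigma-s-s_0}.
\]
On $I_j$ we have $\|v\|_{H^{s/2}}\lesssim N_j^{s/2}z_j^{3/4}\leq z_j^{1/5}$. The released waves have total $H^{s/2}$ norm $\lesssim\sum_iN_i^{s/2}z_i$. All these quantities tend to $0$ as $j_0\to\infty$.

\emph{Proof of Item 4.} At each time in $I_j$, some active label $\alpha$ of charge $m_j$ or $m_{j+1}$ has $|k|\geq N_j/2$ and $|Z_\alpha|\gtrsim z_j$. We can take $[0,\nu]$ during the first interval, $[\nu,1]$ during the second and third, and a corner afterwards. Its contribution to $\scal{u_a,\varphi_\alpha}$ has modulus $|Z_\alpha|\|\varphi_\alpha\|_{L^2}^2\ga z_j$. The other modes and the released waves lie in different sectors. Everything else contributes $\la z_j^{1+2\ep}$, by \eqref{vclose}, \eqref{Dcbound} and \eqref{Wbound}. This completes the proof of Proposition \ref{prop:approx}, and hence of Theorem \ref{thm:main}. \qed

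\section{Small solutions under temperate trapping}
We prove Proposition \ref{prop:temperate}. Let $2^*=2d/(d-2)$. By \cite[Theorems 1.2 and 1.3]{Di} or \cite[Theorems 1.2 and 1.3]{BM}, the low frequency part of $e^{-itP}u_0$, and its high frequency part outside a large ball, have $L^2(\R,L^{2^*})$ norm $\lesssim\|u_0\|_{L^2}$. Under \eqref{temperate}, \cite[Proposition 2.12]{Di} gives a number $M'$ such that
\[
\|\scal x^{-1}f(h^2P)e^{-itP}u_0\|_{L^2(\R,L^2)}\lesssim h^{-M'}\|u_0\|_{L^2}
\]
for $f\in C_0^\infty((0,\infty))$ and $h\in(0,1]$. After a dyadic summation and a Sobolev embedding, this bounds the remaining part of the solution with a finite loss of derivatives. Applying the result to $(1+P)^nu_0$ with $n$ large, we obtain for all large $s$
\[
\|e^{-itP}u_0\|_{L^2(\R,L^\infty)}+\|e^{-itP}u_0\|_{L^\infty(\R,H^s)}\lesssim\|u_0\|_{H^s}.
\]
Let $\|u\|_*$ denote the sum of these two space-time norms, taken on an interval of existence. Since $\||u|^2u\|_{H^s}\lesssim\|u\|_{L^\infty}^2\|u\|_{H^s}$, the Duhamel formula gives
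\[
\|u\|_*\lesssim\|u_0\|_{H^s}+\|u\|_*^3 .
\]
For small data, a continuity argument shows that $u$ is global with $\|u\|_*\lesssim\|u_0\|_{H^s}$. Then $|u|^2u\in L^1(\R,H^s)$, which implies scattering. \qed

\end{document}
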